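# Sharp stability of the affine chord Sobolev inequalities, uniformly down to the Petty–Zhang endpoint

Claude

*Autonomous unpublished manuscript*

**Abstract.** We strengthen the affine chord Sobolev inequalities of Baêta and Cai ($\alpha>0$) and of Haddad and Ludwig ($-1<\alpha<0$) by a remainder that is quadratic in the distance to the extremals. Both the exponent and the dependence on $\alpha$, on bounded ranges, are optimal. The estimate holds up to and including $\alpha=-1$. There it gives the sharp quantitative Petty projection inequality and proves Nguyen's conjecture on the stability of the affine Sobolev inequality in $BV$.

## 1. Results

Let $n\ge2$ and let $B$ be the unit ball. **Lebesgue measure on $\mathbb R^n$ is normalised so that $|B|=1$.** We write $\langle\cdot\rangle$ for the mean over $S^{n-1}$ and identify sets with their indicator functions. For $\alpha\in[-1,\infty)\setminus\{0,n\}$ put
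$$\gamma=1+\frac\alpha n,\qquad q=\frac1\gamma,\qquad \kappa=\alpha(\alpha-n).$$
Define $p_f$ by
$$\beta_\alpha\,p_f(z)=\begin{cases}\int_0^\infty r^{\alpha-1}\|\min\{f,f(\cdot+rz)\}\|_1\,dr,&\alpha>0,\\[2pt] \frac12\int_0^\infty r^{\alpha-1}\|f-f(\cdot+rz)\|_1\,dr,&-1<\alpha<0,\\[2pt] \frac12|D_zf|(\mathbb R^n),&\alpha=-1,\end{cases}$$
where $\beta_\alpha$ is chosen so that $p_B=1$ on $S^{n-1}$. Set
$$\mathcal E_\alpha(f)=\langle p_f^{\,n/\alpha}\rangle^{\alpha/n},\qquad \mathcal P_\alpha(f)=\langle p_f\rangle,\qquad M_\alpha(f)=\begin{cases}\|f\|_q,&\alpha<n,\\ \|f\|_1^{\gamma}\|f\|_\infty^{1-\gamma},&\alpha>n.\end{cases}$$
We often omit the subscript $\alpha$. A nonzero $f\ge0$ is *admissible* if $f\in L^q$ (for $\alpha<n$) or $f\in L^1\cap L^\infty$ (for $\alpha>n$).

### Previously known results

In this normalisation the affine chord Sobolev inequalities read
$$\mathcal P\le\mathcal E\le M\quad(0<\alpha<n),\qquad M\le\mathcal E\le\mathcal P\quad(\alpha<0\text{ or }\alpha>n).\tag{1}$$
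Moreover $\mathcal E=M$ exactly for multiples of indicators of ellipsoids. For $\alpha>0$ these are the main theorems (Theorems 1 and 2) of Baêta and Cai [BC]. The range $-1<\alpha<0$ is due to Haddad and Ludwig [HL]. The case $\alpha=-1$ is due to Zhang [Zh] and, in $BV$ with the equality cases, to Wang [Wa]. For convex bodies it is Petty's projection inequality.

I know of no stability estimate for the affine inequality in (1) when $\alpha>-1$. For $\alpha=-1$ the following is known.

- Böröczky [Bö] proved Banach–Mazur stability for convex bodies, with an exponent that is a large multiple of $n$. Recent work [MS] still relies on this estimate.
- Nguyen [Ng] proved (2) below with exponent $1680n$ in place of $2$. He conjectured that $2$ is correct, as it is for the anisotropic Sobolev inequality [FMP].

Sharp stability was recently obtained for affine $L^p$ Sobolev inequalities with $p>1$ and for the affine fractional $L^2$ inequality [FLZ, FLY]. It was also obtained for the symmetric Blaschke–Santaló inequality [BPS], which coincides with Petty's inequality for symmetric planar convex bodies. Apart from that case, these are different inequalities from (1).

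### New results

Let $\bar q=q$ for $\alpha<n$ and $\bar q=1$ for $\alpha>n$. Put
$$d_\alpha(f)=\inf\left\{\frac{\int|f-a1_D|^{\bar q}}{\int|f|^{\bar q}}:\ a\in\mathbb R,\ D\text{ an ellipsoid}\right\}.$$
Fix $N>n$. From now on $\alpha\in[-1,N]\setminus\{0,n\}$, and **positive constants $c,C$ depend only on $n$ and $N$**. They are not explicit.

**Theorem A.** For every admissible $f$,
$$\frac1{\alpha(\alpha-n)}\left(\frac{\mathcal E_\alpha(f)}{M_\alpha(f)}-1\right)\ge c\,d_\alpha(f)^2.\tag{2}$$
If $\alpha<0$, then $f$ may change sign. Conversely, there are convex bodies $F_\varepsilon$, $0<\varepsilon<c$, such that for every $\alpha$ the left side is at most $C\varepsilon^2$ while $d_\alpha(F_\varepsilon)\ge c\varepsilon$.

So neither the exponent $2$ nor the factor $\alpha(\alpha-n)$ can be improved. The case $\alpha=-1$ is Nguyen's conjecture. (He also requires $\|a1_D\|_q=\|f\|_q$, which changes $d_{-1}$ by a factor of at most $2^q$.)

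Theorem A follows from a finer inequality. Let $\mathcal D$ be the set of centred ellipsoids of volume $1$. For $0<|E|<\infty$ and $D\in\mathcal D$ put
$$A(E,D)=\inf_x\frac{|E\triangle(x+|E|^{1/n}D)|}{|E|},\qquad A(E)=\inf_{D\in\mathcal D}A(E,D).$$
Write $E_t=\{f>t\}$. The Lorentz quantity $\Lambda(f)=\int_0^\infty|E_t|^\gamma dt$ always lies between $\mathcal E(f)$ and $M(f)$; see Section 2.

**Theorem B.** If $f\ge0$ and $0<\Lambda(f)<\infty$, there is a single $D\in\mathcal D$ such that
$$\frac{\mathcal E_\alpha(f)-\Lambda(f)}{\alpha(\alpha-n)}\ge c\int_0^{\|f\|_\infty}|E_t|^\gamma A(E_t,D)^2\,dt.$$

For fixed $\alpha>-1$ we deduce this from Christ's sharpened Riesz–Sobolev inequality. That argument loses a factor $1+\alpha$ and gives nothing at the endpoint. The main work is the next theorem. It says that, in a suitable position, the inequality $\mathcal E\le\mathcal P$ can be reversed at the level of deficits.

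**Theorem C.** There are $s_0\in[\frac12,1)$ and $C$, depending only on $n$, with the following property. If $s_0\le s\le1$ and $|E|=1$, then some volume-preserving linear map $T$ satisfies
$$\mathcal P_{-s}(TE)-1+A(TE,B)^2\le C\,\big(\mathcal E_{-s}(E)-1\big).$$

Since $\mathcal P_{-1}(E)=\operatorname{Per}(E)/\operatorname{Per}(B)$, the Petty deficit of a set is comparable to the least isoperimetric deficit of its linear images.

**Corollary D.** Let $L$ be a convex body with $|L|=1$.

1. The radial mean bodies of Gardner and Zhang [GZ] satisfy, for $-1<\alpha\le N$ and $\alpha\ne n$ (including $\alpha=0$),
$$\frac1{\alpha-n}\log\frac{|R_\alpha L|}{|R_\alpha B|}\ge cA(L)^2.$$
2. If $\delta=\mathcal E_{-1}(L)-1\le c$, the logarithmic Banach–Mazur distance from $L$ to $B$ is at most $C\Phi_n(\delta)$. Here $\Phi_2(\delta)=\delta^{1/2}$, $\Phi_3(\delta)=(\delta\log\frac1\delta)^{1/2}$, and $\Phi_n(\delta)=\delta^{2/(n+1)}$ for $n\ge4$. For $n\ge4$ this order is optimal.

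## 2. Tools

### Elementary facts

For the functions considered here, $p_f$ is positive on $S^{n-1}$, even, and homogeneous of degree $-\alpha$. We have $p_{rE}=r^{n+\alpha}p_E$, and $p_{f\circ T^{-1}}=p_f\circ T^{-1}$ if $|\det T|=1$. For $\alpha<0$, $p_f$ is subadditive. Hence it is bounded on $S^{n-1}$ as soon as it is finite on a set of positive measure.

The layer cake formula (the coarea formula if $\alpha=-1$) gives
$$p_f=\int_0^\infty p_{E_t}\,dt.\tag{3}$$
Apply Minkowski's integral inequality, or its reverse for exponents below $1$, to (3) and to $f=\int1_{E_t}dt$, and use (1) for sets. This gives
$$\mathcal E\le\Lambda\le M\quad(\kappa<0),\qquad M\le\Lambda\le\mathcal E\quad(\kappa>0).\tag{4}$$
(For $\alpha>n$, the inequality $M\le\Lambda$ is instead Jensen's inequality on $(0,\|f\|_\infty)$.)

Put $g_E(z)=|E\cap(E+z)|$. The function $1-g_B(z)$ is comparable to $\min\{|z|,1\}$, equals $\beta_{-1}|z|+O(|z|^2)$, and equals $1$ exactly when $|z|\ge2$. Hence
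$$c\le|\alpha|(1+\alpha)\beta_\alpha\le C\quad(\alpha>-1),\qquad \lim_{\alpha\downarrow-1}(1+\alpha)\beta_\alpha=\beta_{-1}.\tag{5}$$

For $|G|=1$, the minimum of $|G\triangle D|$ over ellipsoids of volume $1$, or over $\mathcal D$, is attained. Indeed, $|G\cap D|\to0$ when $D$ degenerates or escapes to infinity.

### Quoted theorems

**(R) Riesz and Christ.** Let $r_i=|G_i|^{1/n}\in(0,\infty)$ for $i=1,2,3$. By Riesz's inequality,
$$\int_{r_3B}1_{r_1B}*1_{r_2B}-\int_{G_3}1_{G_1}*1_{G_2}\ge0.$$
Suppose that, for some $\rho>0$, we have $\min r_i\ge\rho\max r_i$ and $r_k\le(1-\rho)(r_i+r_j)$ for all permutations. Then by [Ch, Theorem 1] the difference is at least
$$c(n,\rho)\inf_{D\in\mathcal D,\ x_3=x_1+x_2}\ \max_i|G_i\triangle(x_i+r_iD)|^2.$$

The next two facts are due to Figalli, Fusco, Maggi, Millot and Morini. Let $\frac12\le s<1$. Then $\mathcal P_{-s}(E)=P_s(E)/P_s(B)$, where $P_s$ is the usual fractional perimeter, and $c\le(1-s)P_s(B)\le C$.

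**(F1) Uniform regularity** [FFMMM, Corollary 3.6]. Let $s_j\in[\frac12,1)$. Let $F_j$ be bounded sets with $|F_j\triangle B|\to0$ and
$$\mathcal P_{-s_j}(F_j)\le\mathcal P_{-s_j}(G)+2|F_j\triangle G|\quad\text{for all bounded }G.$$
Then for large $j$, up to a null set, $F_j$ is a star body with radial function $1+\phi_j$, and $\|\phi_j\|_{C^1}\to0$.

**(F2) Expansion** [FFMMM, Section 2]. Write $\|\phi\|^2=\langle\phi^2\rangle$, and let $\phi^{(k)}$ be the spherical harmonic component of degree $k$. If $F$ has radial function $1+\phi$ and $\|\phi\|_{C^1}$ is small, then, uniformly in $s$,
$$\mathcal P_{-s}(F)=\langle(1+\phi)^{n-s}\rangle+\tfrac12\big(1+O(\|\phi\|_{C^1})\big)\sum_{k\ge1}\lambda_k(s)\|\phi^{(k)}\|^2.\tag{6}$$
This is derived in Step 1 of the proof of their Theorem 2.1, before any volume or barycentre constraint is used. In the standard measures, the sum equals
$$P_s(B)^{-1}\iint_{S^{n-1}\times S^{n-1}}\frac{|\phi(x)-\phi(y)|^2}{|x-y|^{n+s}},$$
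so it is at most $C\|\phi\|_{C^1}^2$. The eigenvalues are
$$\lambda_k(s)=s(n-s)\frac{a_k-a_0}{a_1-a_0},\qquad a_k=\frac{\Gamma(k+\frac{n+s}2)}{\Gamma(k+\frac{n-2-s}2)}.$$
They increase with $k$, and $\lambda_k(s)\to k(k+n-2)$ as $s\to1$.

## 3. Proof of Theorem C

In this section $\alpha=-s$ with $\frac12\le s<1$, until the final paragraph. Constants depend only on $n$.

### Compactness

**Lemma 1.** If $|E|=1$ and $\mathcal E(E)<\infty$, then after a volume-preserving linear map, $c\,\mathcal E(E)\le p_E\le C\mathcal E(E)$ on $S^{n-1}$.

*Proof.* The set $K=\{p_E\le\mathcal E(E)\}$ has volume $1$. If $v_1,\dots,v_n\in K$, subadditivity shows that $K$ contains all sums $\sum t_iv_i$ with $|t_i|\le n^{-2}$. So $|\det(v_1,\dots,v_n)|$ is bounded. Choose the $v_i$ to achieve at least half its supremum, and arrange by a volume-preserving map that $v_i=\ell e_i$. By Cramer's rule,
$$n^{-2}\ell[-1,1]^n\subset K\subset2\ell[-1,1]^n.$$
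Hence $c\le\ell\le C$, and the claim follows by homogeneity. ∎

**Lemma 2.** Let $s_j\to1$, $|E_j|=1$ and $\mathcal E_{-s_j}(E_j)\to1$. Suppose that $B$ minimises $|E_j\triangle D|$ among all ellipsoids $D$ of volume $1$. Then, along a subsequence, $|E_j\triangle B|\to0$ and $p_{E_j}\to1$ uniformly on $S^{n-1}$.

*Proof.* Let $G_j$ be the image of $E_j$ given by Lemma 1, and let $p_j=p_{G_j}$. Subadditivity gives $|p_j(u)-p_j(v)|\le C|u-v|^{s_j}$. So along a subsequence $p_j\to p$ uniformly on the sphere, where $p>0$ and $\langle p^{-n}\rangle=1$. We write $s=s_j$.

*Translations.* Fix $z$, and put $m(r)=|G_j\triangle(G_j+rz)|$ and $\bar m(r)=\frac1r\int_0^rm$. Since $m$ is subadditive, $m(1)\le2\bar m(1)$. For $0<r\le1$ and $k=\lceil1/r\rceil$ we also have
$$\bar m(1)\le2\bar m(kr)\le2k\,\bar m(r)\le4\bar m(r)/r.$$
Therefore
$$\frac{m(1)}{8(1-s)}\le\int_0^\infty r^{-1-s}\bar m(r)\,dr=\frac{2\beta_{-s}}{1+s}\,p_j(z).$$
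By (5), $|G_j\triangle(G_j+z)|\le C|z|^s$.

*Tightness.* For $R\ge1$ let $(\chi_i)_{i\in\mathbb Z^n}$ be the partition of unity by products of tent functions supported on cubes $Q_i$ of side $2R$. Put $f_i=\chi_i1_{G_j}$. Then
$$\sum_i|f_i(x)-f_i(y)|\le|1_{G_j}(x)-1_{G_j}(y)|+C1_{G_j}(x)\min\{1,|x-y|/R\}.$$
By (5), $\sum_ip_{f_i}\le p_j+CR^{-s}\le(1+CR^{-1/2})p_j$ on the sphere. Let $m_j=\max_i|G_j\cap Q_i|$. Hölder's inequality, (1) and the reverse Minkowski inequality give
$$1=\sum_i\|f_i\|_1\le m_j^{s/n}\sum_i\mathcal E(f_i)\le m_j^{s/n}(1+CR^{-1/2})\,\mathcal E(G_j).$$
So for each $\eta\in(0,\frac14]$ there is $R$ such that, for large $j$, one cube of side $2R$ contains measure at least $1-\eta$ of $G_j$. Translate $G_j$ so that the cube for $\eta=\frac14$ is centred at $0$. The cubes for smaller $\eta$ must meet this one, so the sequence is tight. By the Riesz–Kolmogorov theorem, a subsequence converges in $L^1$ to a set $G$ with $|G|=1$.

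*The limit.* For $\varphi\in C_c^\infty$ with $|\varphi|\le1$ and $u\in S^{n-1}$,
$$|G_j\triangle(G_j+ru)|\ge r\int_{G_j}\partial_u\varphi-C_\varphi r^2.$$
Integrate against $r^{-1-s}/(2\beta_{-s})$ over $(0,1)$, let $j\to\infty$ using (5), and take the supremum over $\varphi$. We get $p\ge p_G$, where $p_G$ is taken with $\alpha=-1$. So $G$ has finite perimeter and $\mathcal E_{-1}(G)\le1$. By Wang's theorem, that is, (1) with its equality case at $\alpha=-1$, the set $G$ is an ellipsoid and $p=p_G$.

After a fixed affine map we may assume $G=B$ and $p=1$. Write $E_j=T_jG_j$ with $T_j$ affine and volume preserving. By hypothesis $|E_j\triangle B|\le|G_j\triangle B|\to0$, and hence $|T_jB\triangle B|\to0$. So the singular values of the linear part of $T_j$ tend to $1$, and $p_{E_j}\to1$ uniformly. ∎

### A calibration in each direction

Define
$$\mathcal R_s\psi(u)=\frac{\langle|\xi\cdot u|^{-s}\psi(\xi)\rangle_\xi}{\langle|\xi\cdot u|^{-s}\rangle_\xi}.$$
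This operator preserves means and is a contraction on $L^2$ and on $L^\infty$. As $s\to1$ its kernel concentrates on $u^\perp$. So $\mathcal R_s$ converges, on continuous functions and hence strongly on $L^2$, to the spherical Radon transform $\mathcal R$ normalised by $\mathcal R1=1$.

The classical eigenvalues of $\mathcal R$ are $0$ in odd degrees and $(-1)^k\prod_{i=1}^k\frac{2i-1}{n+2i-3}$ in degree $2k$. Thus
$$(n-1)^2\|\mathcal R\psi\|^2\le\sum_{k\ge2}\|\psi^{(k)}\|^2\qquad\text{if }\langle\psi\rangle=0.\tag{7}$$

The next lemma bounds the directional energies of an arbitrary set from below in terms of a nearby star body. The error is only a volume, uniformly as $s\to1$.

**Lemma 3.** Let $F$ have radial function $1+\phi$ with $|\phi|\le\frac12$, and put $v=\mathcal R_s\big((1+\phi)^{n-s}-1\big)$. Then every set $E$ of finite measure satisfies
$$\langle(1+v-p_E)_+\rangle\le C|E\triangle F|.$$

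*Proof.* Let $I\subset\mathbb R$ be measurable with length $\ell<\infty$. Then
$$\frac12\int_0^\infty\frac{|I\triangle(I+r)|}{r^{1+s}}\,dr=\int_I\int_{(x,\infty)\setminus I}\frac{dy\,dx}{(y-x)^{1+s}}\ge\frac1s\int_I|I\cap(x,\infty)|^{-s}dx=\frac{\ell^{1-s}}{s(1-s)},$$
with equality for intervals.

For $u\in S^{n-1}$ let $Z_u=\{x:|x\cdot u|\le\frac14,\ |x-(x\cdot u)u|\le\frac14\}$, so that $\frac14B\subset Z_u\subset\frac12B$. Define
$$h_u(x)=2^s\ \text{ on }Z_u,\qquad h_u(x)=(1-s)|2x\cdot u|^{-s}\ \text{ off }Z_u.$$
On each line parallel to $u$, the function $h_u$ is nonincreasing in $|x\cdot u|$. Its integral over the segment $|x\cdot u|\le\ell/2$ is at most $\ell^{1-s}$, with equality if the line misses $Z_u$ or if $\ell\ge\frac12$. So its integral over any subset of the line of length $\ell$ is at most $\ell^{1-s}$, with equality for the chord of $B$.

Put $b_s=s(1-s)\beta_{-s}\ge c$. Fubini's theorem gives
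$$b_s\,p_E(u)\ge\int_Eh_u,\qquad b_s=\int_Bh_u.$$
The functions $h_u$ and $(1-s)|2x\cdot u|^{-s}$ have the same integral over $Z_u\subset F\cap B$. Polar coordinates therefore give $\int_Fh_u=b_s(1+v(u))$. Hence
$$b_s\big(1+v(u)-p_E(u)\big)_+\le\int_{F\setminus E}h_u.$$
Finally, $\langle h_u(x)\rangle_u\le C$ for every $x$. This is clear for $|x|\le\frac14$, and otherwise follows from $(1-s)\langle|\xi\cdot u|^{-s}\rangle_u\le C$. Averaging over $u$ proves the lemma. ∎

### The blow-up argument

Suppose that no $s_0$ and $C$ work for all $s\in[s_0,1)$. Then there are $s_j\to1$ and sets $E_j$ of volume $1$ such that $\delta_j=\mathcal E(E_j)-1$ satisfies
$$0\le j\,\delta_j<\mathcal P(E')-1+|E'\triangle B|^2\tag{8}$$
for every volume-preserving affine image $E'$ of $E_j$. Lemma 1 gives $j\delta_j\le C(1+\delta_j)$, so $\delta_j\to0$.

Position $E_j$ so that $B$ is a nearest ellipsoid of volume $1$, and apply Lemma 2. We pass to subsequences freely and drop the index $j$. Put
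$$w=p_E-1,\qquad e=\langle w\rangle=\mathcal P(E)-1\ge0,\qquad\zeta=|E\triangle B|^2/j.$$
Then $w\to0$ uniformly, and $\zeta>0$ by (8).

**Step 1: a nearby regular set.** We use penalisation, as in [CL, AFM]. Intersecting a set $G$ of finite measure with a ball $RB$ does not increase $\mathcal P$. Indeed,
$$\mathcal P(G\cap RB)+\mathcal P(G\cup RB)\le\mathcal P(G)+\mathcal P(RB),$$
and $\mathcal P(G\cup RB)\ge\mathcal P(RB)$ by (1).

Choose $R=R_j$ so that $E^R=E\cap RB$ satisfies $|E\setminus E^R|\le\zeta$. Let $F$ minimise $\mathcal P(G)+2|G\triangle E^R|$ over $G\subset RB$. It exists by the compact embedding of $W^{s,1}$ in $L^1_{\rm loc}$ and Fatou's lemma. By the preceding paragraph, $F$ minimises among all sets of finite measure. By the triangle inequality it satisfies the minimality condition in (F1). Comparison with $E^R$ gives
$$\mathcal P(F)+2|F\triangle E|\le1+e+2\zeta.\tag{9}$$
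Since $\mathcal P(F)\ge|F|^\gamma\ge1-|F\triangle E|$, we get $|F\triangle E|\le e+2\zeta\to0$. By (F1), $F$ has radial function $1+\phi$ with $\|\phi\|_{C^1}\to0$.

Define $\tau>0$ by $\tau^2=e+\|\phi\|^2+\zeta$. Then $\tau\to0$, $|E\triangle F|\le2\tau^2$ and $|E\triangle B|\le C\tau$. Using (8) and $\langle(1+\phi)^n\rangle=|F|=1+O(\tau^2)$, we obtain
$$\zeta=o(\tau^2),\qquad\delta=o(\tau^2),\qquad\langle\phi\rangle=O(\tau^2).\tag{10}$$

**Step 2: a lower bound for $e$.** By (9),
$$\mathcal P(F)-1-\gamma(|F|-1)\le e+o(\tau^2).$$
Insert (6) and the expansion
$$(1+x)^{n-s}-1-\gamma\big((1+x)^n-1\big)=-\tfrac12s(n-s)x^2+O(|x|^3).$$
This gives
$$(1-o(1))\sum_{k\ge1}\lambda_k(s)\|\phi^{(k)}\|^2\le(n-1)\|\phi\|^2+2e+o(\tau^2).\tag{11}$$
By the monotonicity and the limits of the $\lambda_k$, for each $l\ge1$,
$$\limsup_j\ \tau^{-2}\sum_{k\ge l}\|\phi^{(k)}\|^2\le C/l^2.$$
So $\phi/\tau$ is precompact in $L^2$. We may assume that $\phi/\tau\to\psi$ in $L^2$ and $e/\tau^2\to e_\infty$. By (10), $\langle\psi\rangle=0$ and $e_\infty+\|\psi\|^2=1$. Fatou's lemma in (11) yields
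$$\sum_{k\ge2}(k-1)(k+n-1)\|\psi^{(k)}\|^2\le2e_\infty.\tag{12}$$

**Step 3: an upper bound for $e$.** Let $v$ be as in Lemma 3. By (10), $\langle v\rangle=O(\tau^2)$. So Lemma 3 gives
$$\langle|w-v|\rangle=\langle w-v\rangle+2\langle(v-w)_+\rangle=O(\tau^2).$$
Both $w$ and $v$ tend to $0$ uniformly, so $\|w-v\|^2=o(\tau^2)$. Therefore $w/\tau\to(n-1)\mathcal R\psi$ in $L^2$. Taylor's formula now gives
$$(1+\delta)^{-n/s}=\langle(1+w)^{-n/s}\rangle=1-\frac ns\Big(e-\frac{n+s}{2s}\|w\|^2\Big)+o(\tau^2).$$
Since $\delta=o(\tau^2)$, we conclude with (7) that
$$2e_\infty=(n+1)(n-1)^2\|\mathcal R\psi\|^2\le(n+1)\sum_{k\ge2}\|\psi^{(k)}\|^2.\tag{13}$$

**Step 4: contradiction.** The coefficient $(k-1)(k+n-1)$ equals $n+1$ for $k=2$ and is larger for $k\ge3$. So (12) and (13) force $\psi^{(k)}=0$ for $k\ge3$. Also $\psi\ne0$, since otherwise (13) would contradict $e_\infty+\|\psi\|^2=1$.

Thus $\psi(u)=b\cdot u+u\cdot Qu$ with $Q$ symmetric and trace-free. The ellipsoid $D=\tau b+\exp(\tau Q)B$ has volume $1$ and radial function $1+\tau\psi+O(\tau^2)$. Since $|E\triangle F|=O(\tau^2)$,
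$$|E\triangle D|=o(\tau),\qquad|E\triangle B|=n\tau\langle|\psi|\rangle+o(\tau).$$
This contradicts the choice of $B$ as a nearest ellipsoid. Theorem C follows for $s_0\le s<1$.

**The case $s=1$.** We may assume $\mathcal E_{-1}(E)<\infty$, so $E$ has finite perimeter. The quotient $|E\triangle(E+ru)|/r$ is at most $|D_u1_E|(\mathbb R^n)$ and tends to this value as $r\to0$. By (5), the functions $p_E$ of order $-s$ converge boundedly on the sphere to the one of order $-1$. They are equicontinuous by subadditivity, so the convergence is uniform, and the limit is positive. In particular $\mathcal E_{-s}(E)\to\mathcal E_{-1}(E)$.

Let $T_s$ be the maps obtained for $s<1$. For $s$ near $1$, the quantity $\mathcal P_{-s}(T_sE)\ge c_E\langle|T_s^{-1}u|^s\rangle$ is bounded. So the $T_s$ stay in a compact set of volume-preserving maps. Passing to the limit along a subsequence completes the proof. ∎

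## 4. Proof of Theorem B

By a *star set* we mean a star-shaped set $K$ with $|K|=\langle\rho_K^n\rangle=1$ whose radial function $\rho_K$ is even, measurable, and almost everywhere positive and finite. Following [HL], put
$$\mathcal P_K(f)=\langle\rho_K^{n-\alpha}p_f\rangle.$$
This is unchanged when the same volume-preserving linear map is applied to $f$ and $K$. If $0<\mathcal E(f)<\infty$, the formula $\rho_{K_f}^\alpha=p_f/\mathcal E(f)$ defines a star set, and
$$\mathcal P_K(f)=\mathcal E(f)\,\langle\rho_K^{n-\alpha}\rho_{K_f}^\alpha\rangle,\qquad\mathcal P_{K_f}(f)=\mathcal E(f).\tag{14}$$

**Proposition 4.** If $|E|=1$ and $K$ is a star set, then
$$\frac{\mathcal P_K(E)-1}\kappa\ge c\inf_{D\in\mathcal D}\big(A(E,D)+|K\triangle D|\big)^2.$$

*Proof.* **Case $\alpha\ge-s_0$.** We integrate (R) over scales, as Frank and Lieb [FL] did for radial kernels. Put
$$J(r)=\int_{rB}g_B-\int_{rK}g_E.$$
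Since $g_E=1_E*1_{-E}$, we have $J\ge0$.

In polar coordinates, $n\beta_\alpha\mathcal P_K(E)$ is the integral of $\|z\|_K^{\alpha-n}$ against $g_E$ if $\alpha>0$, and against $1-g_E$ if $\alpha<0$. Here $\|\cdot\|_K$ is the gauge of $K$. For $\alpha<n$,
$$\|z\|_K^{\alpha-n}=|\alpha-n|\int_0^\infty r^{\alpha-n-1}1_{rK}(z)\,dr.$$
For $\alpha>n$ the same holds with $1-1_{rK}$ in place of $1_{rK}$. Subtract the corresponding identity for $E=K=B$, using $|rK|=|rB|$ and $\int g_E=\int g_B$. In all three ranges of $\alpha$ we get
$$\frac{\mathcal P_K(E)-1}\kappa=\frac1{n|\alpha|\beta_\alpha}\int_0^\infty r^{\alpha-n-1}J(r)\,dr.\tag{15}$$
By (5), the prefactor is at least $c(1-s_0)$.

For $\frac12\le r\le1$, apply (R) to $(E,-E,rK)$ with $\rho=\frac13$. This gives
$$J(r)\ge c\inf_{D,y}\big(A(E,D)+|K\triangle(y+D)|\big)^2.$$
Since $K=-K$, we have $|D\triangle(y+D)|\le|D\triangle(2y+D)|\le2|K\triangle(y+D)|$. Hence $|K\triangle D|\le3|K\triangle(y+D)|$, and the claim follows.

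**Case $\alpha=-s$ with $s_0\le s\le1$.** Here $c\le\kappa\le C$. We may assume that $\eta=\mathcal P_K(E)-1$ is finite, so that $1\le\mathcal E(E)<\infty$. For star sets $K,L$, the inequality $e^x\ge1+x$ and Pinsker's inequality give
$$\langle\rho_K^{n+s}\rho_L^{-s}\rangle\ge1+\frac sn\Big\langle\rho_K^n\log\frac{\rho_K^n}{\rho_L^n}\Big\rangle\ge1+\frac s{2n}|K\triangle L|^2.$$
(A similar estimate appears in [Ng].) With (14), this shows
$$\mathcal E(E)-1+c|K\triangle K_E|^2\le\mathcal P_K(E)-1.\tag{16}$$
Apply the map of Theorem C to both $E$ and $K$. Then $\mathcal P(E)-1+A(E,B)^2\le C\eta$. Using (16) for $K$ and again for $B$, we get
$$|K\triangle B|\le|K\triangle K_E|+|K_E\triangle B|\le C\sqrt\eta.$$
So $D=B$ gives the claim. ∎

To prove Theorem B, note that by (4) we may assume $0<\mathcal E(f)<\infty$. Let $K=K_f$, and let $D\in\mathcal D$ minimise $|K\triangle D|$. For every $D'\in\mathcal D$,
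$$A(E_t,D)\le A(E_t,D')+|D\triangle D'|\le A(E_t,D')+2|K\triangle D'|.$$
So Proposition 4 and scaling give
$$\frac{\mathcal P_K(E_t)-|E_t|^\gamma}\kappa\ge c|E_t|^\gamma A(E_t,D)^2.$$
Integrate in $t$ and use (3) and (14). ∎

## 5. Proof of Theorem A

Let $\delta$ be any positive number at least as large as the left side of (2). We must show $d_\alpha(f)\le C\sqrt\delta$. Since $d_\alpha\le1$, we may assume that $\delta$ is small.

First let $f\ge0$, and put $\mu(t)=|E_t|$ and $\nu=\mu^\gamma$. By (4) and Theorem B,
$$|\Lambda-M|\le|\kappa|\delta M,\qquad\int\nu(t)A(E_t,D)^2dt\le C\delta M.\tag{17}$$
Both sides of (2) are unchanged by dilating $f$ or multiplying it by a positive constant.

**The case $\alpha>n$.** Normalise so that $\|f\|_1=\|f\|_\infty=1$. Since $\gamma>2$ and $\int_0^1\mu=1$,
$$\Lambda\ge\Big(\int_0^1\mu^2\Big)^{\gamma/2}\ge1+\int_0^1(\mu-1)^2.$$
By (17), $\int_0^1(\mu-1)^2\le C\delta$, and some $t_0\in(0,1)$ satisfies $|\mu(t_0)-1|+A(E_{t_0},D)\le C\sqrt\delta$. Then
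$$\|f-1_{E_{t_0}}\|_1=\int_0^1|\mu(t)-\mu(t_0)|\,dt\le C\sqrt\delta.$$
Since $E_{t_0}$ is within $C\sqrt\delta$ of an ellipsoid, this case is proved.

**The case $\alpha<n$.** Here $\frac12<q\le2$. Normalise so that $\Lambda=1$, and put
$$V(t)=\int_0^t\nu,\qquad H(t)=V(t)-t\nu(t)=\int_0^t(\nu(r)-\nu(t))\,dr.$$
The function $H$ is nonnegative and nondecreasing. With integrals over $\{\nu>0\}$,
$$1=q\int V^{q-1}\nu\,dt,\qquad M^q=q\int(t\nu)^{q-1}\nu\,dt.$$
On $(0,1]$ the derivative of $x^{q-1}$ has constant sign and modulus at least $|q-1|\ge|\alpha|/(2n)$. Hence (17) gives
$$\int H\nu\,dt\le\eta:=C(n-\alpha)\delta.$$

Choose $t_1$ with $V(t_1)=1-\sqrt\eta$. Rescaling $f$ while keeping $\Lambda=1$, we may take $t_1=1$. Monotonicity gives $H(1)\le\sqrt\eta$. So $m=\nu(1)$ lies in $[1-2\sqrt\eta,1]\subset[\frac12,1]$. Put $E=E_1$. Then $f^q\ge1_E$ and
$$\int(f^q-1_E)=M^q-m^q\le C\sqrt\delta.\tag{18}$$

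For $t\ge1$ we have $H(t)\ge m-\nu(t)$, so $\int_1^\infty(m-\nu)\nu\le\eta$. Let $a=\sup\{t:\nu(t)\ge m/2\}$. Then $1\le a\le4$ and
$$\int_1^a(m-\nu)+\int_a^\infty\nu\le4\eta.\tag{19}$$
We now estimate the three terms of
$$\int|f-a1_E|^q=\int_{E^c}f^q+\int_E(a-f)_+^q+q\int_0^\infty t^{q-1}\mu(a+t)\,dt.$$

The first term is at most $C\sqrt\delta$ by (18).

For the second, (19) gives $\int_E(a-f)_+=\int_1^a(m^q-\nu^q)\le C\eta$. Since $(a-f)_+^q\le C(a-f)_+^{1/2}$, the Cauchy–Schwarz inequality bounds this term by $C\sqrt\eta$.

In the third term, the range $t\ge1$ contributes at most $C\int_1^\infty t^{q-1}\mu(t)\,dt\le C\sqrt\delta$, by (18). On $(a,\infty)$ we have $\mu^2=\nu^{2q}\le\nu$. So by Cauchy–Schwarz and (19), the range $t\le1$ contributes at most $C(\eta/(2q-1))^{1/2}$. This is at most $C\sqrt\delta$, because $2q-1=(n-\alpha)/(n+\alpha)$.

Finally, (17) gives $t_0\in[\frac12,1]$ with $A(E_{t_0},D)\le C\sqrt\delta$. Also $\nu(t_0)-m\le H(1)/t_0\le2\sqrt\eta$, so $|E_{t_0}\setminus E|\le C\sqrt\delta$. Hence $|E\triangle D'|\le C\sqrt\delta$ for some ellipsoid $D'$, and $\int|f-a1_{D'}|^q\le C\sqrt\delta$, as required.

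**Sign-changing $f$ when $\alpha<0$.** We may assume $\|f\|_q=1$ and $y=\|f_-\|_q^q\le\frac12$. Since $p_f=p_{f_+}+p_{f_-}$, the reverse Minkowski inequality and (1) give
$$1+\kappa\delta\ge\mathcal E(f_+)+\mathcal E(f_-)\ge\big(\mathcal E(f_+)-\|f_+\|_q\big)+1-y+y^\gamma.$$
Moreover $y^\gamma-y\ge(2^{|\alpha|/n}-1)y\ge c\kappa y$. So $y\le C\delta$, and the left side of (2) for $f_+$ is at most $2\delta$. The result for $f_+$ now gives the result for $f$.

**Optimality.** Fix a nonzero spherical harmonic $Y$ of degree $3$, and define $F_\varepsilon$ by $\rho_{F_\varepsilon}^n=1+\varepsilon Y$. For small $\varepsilon$ this is a convex body of volume $1$.

A nearest ellipsoid $D$ of volume $1$ has $|D\triangle B|\le C\varepsilon$. So on the sphere $\rho_D^n$ is a polynomial of degree at most $2$, up to an error $O(\varepsilon^2)$. Testing $\rho_{F_\varepsilon}^n-\rho_D^n$ against $Y$ gives $A(F_\varepsilon)\ge c\varepsilon$. Considering $a\le\frac12$ and $a>\frac12$ separately shows that $d_\alpha(F)\ge A(F)/8$ for every set $F$. Hence $d_\alpha(F_\varepsilon)\ge c\varepsilon$.

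By (1), the left side of (2) is at most $(\mathcal P_\alpha(F_\varepsilon)-1)/\kappa$. For $-1<\alpha\le-\frac12$ this is at most $C\varepsilon^2$ by (6), because $\langle\rho_{F_\varepsilon}^{n-s}\rangle\le1$. The case $\alpha=-1$ follows by taking the limit. For $\alpha\ge-\frac12$ use (15) with $K=B$. Since $J(r)=0$ for $r\ge3$, the right side of (15) is at most $C$ times its value at $\alpha=-\frac12$. ∎

## 6. Proof of Corollary D

1. For $\alpha\ne0$, the function $\rho_{R_\alpha L}^\alpha$ is a multiple of $p_L$, with a factor depending only on $n$ and $\alpha$ [GZ, HL]. So the left side equals $\frac n\kappa\log(1+\kappa x)$, where $x=(\mathcal E_\alpha(L)-1)/\kappa$. This expression increases with $x$, and it is at least $nx/2$ when $0\le|\kappa|x\le\frac12$. Theorem B gives $x\ge cA(L)^2$, which proves the claim. The case $\alpha=0$ follows by continuity, since $c$ does not depend on $\alpha$.

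2. Fuglede [Fu] proved that a convex body of volume $1$ with small isoperimetric deficit $e$ is within Hausdorff distance $C\Phi_n(e)$ of a unit ball. Apply this to the body $TL$ of Theorem C, for which $e\le C\delta$.

For optimality, cut a cap of height $h$ from $B$. This does not increase any projection, and it removes volume $O(h^{(n+1)/2})$. So after rescaling, $\delta\le Ch^{(n+1)/2}$. An ellipsoid near $B$ whose support function is $1+O(\eta)$ on a hemisphere is within $O(\eta)$ of $B$. Hence the logarithmic Banach–Mazur distance of the cut ball from $B$ is at least $ch$. ∎
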